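\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\FI}{\mathsf{FI}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}

\title{Polynomial Query Lower Bounds for Log-Concave Sampling\\
in R\'enyi Divergence via Hidden Staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that sampling from a well-conditioned log-concave distribution on $\R^d$ takes polynomially many queries in $d$ once the output must be accurate on rare events.
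Consider potentials with condition number $2$ and a known minimizer.
We show that any algorithm making $Q \le c\,d^{1/4}/\log^5 d$ queries in expectation has, on some target, R\'enyi error $\tilde\Omega(d/Q^3)$ at every order $q \ge CQ$.
Hence constant error in R\'enyi divergence of order $q$ needs $\tilde\Omega(\min\{q,d^{1/4}\})$ queries, a perfect sample needs $\tilde\Omega(d^{1/4})$ queries, and even an $\exp(d^{0.99})$-warm start needs $d^{\Omega(1)}$ queries.
In total variation distance, $d^{o(1)}$ queries are known to suffice for the same class.
The bounds hold for all randomized adaptive algorithms, even with access to higher derivatives.
They also identify, up to logarithms, the largest step size at which the restricted Gaussian oracle of the Proximal Sampler can be implemented with bounded density ratio and polylogarithmically many queries.
The proof plants a staircase between the query points and conceals its values in a multiscale Gaussian field.
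\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We show that the dimension dependence of log-concave sampling changes from subpolynomial to polynomial when the notion of error becomes strong enough.
Section~\ref{Sec:IntroSampling} explains the question and our answer, and Section~\ref{Sec:IntroTechnique} outlines the construction behind the proof.

\subsection{Query Complexity of Sampling in Strong Divergences}
\label{Sec:IntroSampling}

The benchmark problem in the theory of sampling is to draw from $\nu \propto e^{-V}$ on $\R^d$, given queries to a strongly convex and smooth potential $V$.
Much of the theory pursues two goals: reducing the dependence on $d$, and strengthening the sense in which the output law $\rho$ is close to $\nu$.

The first goal has seen rapid progress.
At bounded condition number, the cost of high-accuracy sampling went from $d^{1/2}$~\cite{FYC23,AC23} to $d^{1/3}$~\cite{CCRZ26}, to $d^{1/4}$ from a warm start~\cite{CCLZ26a,YGC26}, and to $d^{1/5}$~\cite{CCLZ26b}.
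In total variation (TV) distance, $d^{o(1)}$ queries suffice at constant error~\cite{OpenAI26}, and also at inverse polynomial error~\cite{Guo26}.

The second goal is closely tied to the Proximal Sampler~\cite{LST21,CCSW22}, whose convergence in strong divergences rests on the fact that it has no bias.
For example, Wibisono~\cite{W25} proves exponential convergence in relative Fisher information.
He turns this into an algorithm by implementing every step exactly, which takes a step size of order $1/d$.
Stronger guarantees are needed in several places.
Many mixing time theorems assume an \emph{$M$-warm start}, meaning $\rho \le M\nu$.
Pure differential privacy calls for pointwise control of $\rho/\nu$~\cite{MV21}, and \emph{perfect sampling} asks for $\rho = \nu$.
Known bounds in R\'enyi divergence of order $q$ usually deteriorate with $q$, and say nothing at $q = \infty$; see the discussion in~\cite{KZ24}.
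Can the two goals be met at once?

\paragraph{Our work.}
We show that they cannot.
Suppose $I \preceq \nabla^2 V \preceq 2I$ and the minimizer of $V$ is known.
Up to constants and powers of $\log d$, every algorithm obeys the following lower bounds.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
Guarantee on the output & Expected number of queries \\ \hline
R\'enyi divergence of order $q$ at most $1$ & $\min\{q,\; d^{1/4}\}$ \\
$M$-warm start, $\rho \le M\nu$ & $\min\{(d/\log M)^{1/3},\; d^{1/4}\}$ \\
Perfect sample, $\rho = \nu$ & $d^{1/4}$ \\
Uniform score error, $\sup\|\nabla\log(\rho/\nu)\| \le 1$ & $d^{1/4}$ \\
TV distance at most $\varepsilon$ & $\min\{\sqrt{\log(1/\varepsilon)},\; d^{1/4}\}$
\end{tabular}
\end{center}
The algorithm need not be a Markov chain, and its computation between queries is unrestricted.
For comparison with the second row, a Gaussian centered at the minimizer is $e^{O(d)}$-warm and costs no queries.
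With $d^{o(1)}$ queries one cannot do better than $\exp(d^{1-o(1)})$.

\paragraph{Analogy with optimization.}
For a well-conditioned convex function, the objective gap, the squared gradient norm and the squared distance to the minimizer agree up to constants.
The choice among them does not affect the complexity of optimization.
The results of~\cite{CCSW22,W25} give a similar picture for the Proximal Sampler with exact steps, where KL divergence and relative Fisher information decay at the same rate.
Once the queries inside the steps are counted, our results show that the choice of error criterion can change the exponent of $d$.

\paragraph{Related work.}
At bounded condition number and constant TV error, Gaussian targets give a lower bound of order $\log d$~\cite{Chewi23}.
The best general bound we know is $\exp(\Omega(\log^{1/3} d))$, due to Zhou and Suzuki~\cite{ZS26a}.
The same authors~\cite{ZS26b} show that Gaussian sampling to TV error $\varepsilon$ needs a worst-case budget of order $\min\{d, \log(d/\varepsilon)\}$.
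This is polynomial for exponentially small $\varepsilon$, but it concerns neither constant error nor expected cost, which is the relevant measure for rejection sampling.
Polynomial lower bounds are also known for particular Metropolized algorithms~\cite{LST21b}.
Polynomial-time algorithms with pointwise guarantees appear in~\cite{MV21,KZ24}.

\subsection{Hiding a Staircase in a Gaussian Field}
\label{Sec:IntroTechnique}

We describe the idea informally, ignoring logarithms.
Project the $K$ query points of an algorithm onto a line.
They leave many gaps, including far out in the tail of the target.
Add to $V$ a smooth step of height $h$ in each of $K$ such gaps.
This staircase lowers the target probability of the tail beyond it by a factor $e^{-hK}$, and it changes no derivative of $V$ at any query point.

The staircase does change the values of $V$, so an algorithm could notice it.
To prevent this, we first add to $V$ a Gaussian field with small Hessian.
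Even given its derivatives at the query points, the field has an uncertainty of about $\sqrt d/K^2$ across each gap.
The values are then seen through a Gaussian channel, and shifting them by the staircase lowers the probability of a typical transcript by a factor of only $\exp(-h^2K^5/d)$.
With $h \approx d/K^4$, the algorithm overweights the tail by $\exp(d/K^3)$.
The staircase must be fixed before the algorithm runs, and guessing the gaps and the shifted values costs $\exp(O(K\log K))$.
The gain wins when $K \ll d^{1/4}$.

Several ingredients have earlier sources.
Zhou and Suzuki~\cite{ZS26a} use Gaussian fields as hard instances for sampling and treat queries as adaptive linear measurements.
Their test concerns typical events, while ours concerns rare ones.
Perturbing a function between query points is classical in lower bounds for numerical integration.
Our interpolation follows the extension method via random partitions of Lee and Naor~\cite{LN05}, with randomly shifted grids as in~\cite{DIIM04,RR07}.

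\subsection{Contributions}

The main result is a lower bound on the R\'enyi and TV errors of any algorithm in terms of its expected number of queries (Theorem~\ref{Thm:Main}).
It gives the table above (Corollary~\ref{Cor:Complexity}).
A two-query sampler shows that, for polylogarithmically many queries, the R\'enyi bound is tight up to logarithms in both the dimension and the condition number (Proposition~\ref{Prop:Two}).
Together these locate a step size threshold for the Proximal Sampler (Corollary~\ref{Cor:RGO}).
We do not prove matching upper bounds for the exponents $1/4$ and $1/3$.

The key technical step is the construction of a Gaussian field that has a small Hessian and can cheaply imitate a staircase on any set of $K$ points (Lemma~\ref{Lem:Field}).

\section{Preliminaries and Reviews}

\subsection{Notations}

Throughout, $d \ge 3$.
We write $\|\cdot\|$ for the Euclidean norm or the norm of a Hilbert space, and $\|\cdot\|_\op$ for the operator norm.
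The letters $c, C$ denote positive universal constants that may change between occurrences.
Numbered constants such as $C_0$ are universal and fixed.
The notation $\tilde\Omega$ hides powers of $\log d$.

\subsection{R\'enyi Divergence and Relative Fisher Information}

For $1 < q < \infty$, the \emph{R\'enyi divergence} is
$$\sR_q(\rho\,\|\,\nu) = \frac{1}{q-1}\log \E_\nu\left[\left(\frac{\rho}{\nu}\right)^q\right],$$
with value $+\infty$ unless $\rho \ll \nu$.
It is nondecreasing in $q$.
Its limit $\sR_\infty(\rho\,\|\,\nu)$ is the least $\log M$ for which $\rho \le M\nu$.
By H\"older's inequality, every event $A$ satisfies
\begin{equation}\label{Eq:Holder}
\rho(A) \le \left(e^{\sR_q(\rho\,\|\,\nu)}\,\nu(A)\right)^{1-1/q}.
\end{equation}
We write $\TV(\rho,\nu) = \sup_A|\rho(A)-\nu(A)|$.
The relative Fisher information $\FI(\rho\,\|\,\nu) = \E_\rho\|\nabla\log(\rho/\nu)\|^2$ is the mean square of the score error, and we call $\sup_x\|\nabla\log(\rho/\nu)(x)\|$ the \emph{uniform score error}.

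\subsection{Well-Conditioned Targets}

For $0 < \delta \le \frac12$, let $\V_\delta$ be the set of $V \in C^\infty(\R^d)$ with
$$V(0) = 0, \qquad \nabla V(0) = 0, \qquad (1-\delta) I \preceq \nabla^2 V \preceq (1+\delta) I,$$
and let $\nu_V \propto e^{-V}$.
After rescaling, $\delta = \frac13$ corresponds to $I \preceq \nabla^2V \preceq 2I$.
Each $\nu_V$ is $\frac12$-strongly log-concave.
By the Poincar\'e and log-Sobolev inequalities~\cite{BGL14}, every $G$-Lipschitz function $\phi$ and every $s \in \R$ therefore satisfy
\begin{equation}\label{Eq:Conc}
\mathrm{Var}_{\nu_V}(\phi) \le 2G^2, \qquad \log \E_{\nu_V} e^{s\phi} \le s\,\E_{\nu_V}\phi + s^2G^2 .
\end{equation}

\subsection{Query Model}

Fix any finite order of differentiation.
A \emph{query} at $u \in \R^d$ returns $V(u)$ and all partial derivatives of $V$ at $u$ up to that order.
None of our constants depend on the order.

An \emph{algorithm} has a random seed and Borel rules which, given the seed and any sequence of past answers, either choose the next query or stop and output a point.
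For $Q \ge 1$, we call it a \emph{$Q$-query sampler for $\V_\delta$} if it makes at most $Q$ queries in expectation on every $V \in \V_\delta$.
We write $\rho_V$ for the law of its output.

\subsection{Review of Gaussian Fields}

Let $W$ be the isonormal process on a separable Hilbert space $\cH$.
Thus $W$ is linear and $W(v) \sim \N(0,\|v\|^2)$.
If $\Phi\colon\R^d\to\cH$ is smooth, then the field $f(u) = W(\Phi(u))$ has a smooth version with $\partial^\alpha f(u) = W(\partial^\alpha\Phi(u))$.

Let $(Z_x)$ be a continuous centered Gaussian process on a compact set, with variances at most $s^2$.
Let $n(\epsilon)$ be the covering number of the index set in the metric $\|Z_x - Z_{x'}\|_{L^2}$.
The Dudley and Borell--TIS inequalities~\cite{AT07} state that, for $\lambda > 0$,
\begin{equation}\label{Eq:Dudley}
\E\sup Z \le C\int_0^{2s}\sqrt{\log n(\epsilon)}\,d\epsilon, \qquad \P(\sup Z \ge \E \sup Z + \lambda s) \le e^{-\lambda^2/2}.
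\end{equation}

\section{Behavior of a Gaussian Field under Shifts of Its Values}
\label{Sec:Field}

We present the two tools that conceal the staircase.

\subsection{A Multiscale Field with Small Hessian}

The first tool is a field whose values at $K$ points can be shifted at small cost while all its derivatives there stay fixed.
The points may be arbitrarily close together.
The proof is in Section~\ref{Sec:FieldProof}.

\begin{lemma}\label{Lem:Field}
Let $1 \le K \le d$ be an integer and let $\epsilon > 0$.
Put $R = 12\sqrt d$ and $r_0 = \sqrt d/(144K)$.
There are a separable Hilbert space $\cH$ and a smooth map $\Phi\colon\R^d\to\cH$ with the following properties.
\begin{enumerate}
\item[(i)] With probability at least $1-2e^{-8d}$, the field $f = W(\Phi(\cdot))$ satisfies $\sup_{\|u\|\le R}\|\nabla^2f(u)\|_\op \le \epsilon$.
\item[(ii)] Let $u_0 = 0, u_1,\dots,u_K$ have norm at most $R$, and let $h > 0$.
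Suppose $o_0 = 0, o_1,\dots,o_K \in h\Z$ satisfy
\begin{equation}\label{Eq:Lip}
|o_j - o_k| \le \frac{h}{r_0}\,\|u_j-u_k\| \qquad \text{for all } j,k.
\end{equation}
Then there is $F \in \cH$ with $\langle F,\Phi(u_j)\rangle = o_j$ and $\langle F,\partial^\alpha\Phi(u_j)\rangle = 0$ for all $j$ and all multi-indices $\alpha \ne 0$, and
$$\|F\|^2 \le \frac{C_1 h^2K^5\log^{18}d}{\epsilon^2 d}.$$
\end{enumerate}
\end{lemma}

\subsection{Change of Measure under Adaptive Queries}

The vector $F$ above depends on the query points, which in turn depend on the field.
So we cannot apply the Cameron--Martin formula with a fixed shift.
The second tool is an adaptive version of it.

Consider a procedure with a seed independent of $W$.
For $i = 1,\dots,n$ it chooses $v_i \in \cH$ as a measurable function of the seed and the earlier answers, and receives
$$y_i = W(v_i) + a_i,$$
where $a \in \R^n$ is a fixed vector of offsets.
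The \emph{transcript} $T$ consists of the seed and $y_1,\dots,y_n$, and it determines $v_1,\dots,v_n$.
Let $\E_a$ denote expectation over $T$ when the offsets are $a$.
The following is proved in Section~\ref{Sec:ShiftProof}.

\begin{lemma}\label{Lem:Shift}
Fix $a \in \R^n$ and $\beta \ge 0$.
Let $w(T) \in [0,1]$ be measurable.
Suppose that whenever $w(T) > 0$, there is $F \in \cH$ with $\|F\|^2 \le \beta$ and $\langle F,v_i\rangle = a_i$ for all $i$.
Then
$$\E_a[w] \ge e^{-\beta}\,(\E_0[w])^2.$$
\end{lemma}

\section{Lower Bounds for Sampling}
\label{Sec:Lower}

Section~\ref{Sec:Main} states the main theorem.
Section~\ref{Sec:Complexity} converts it into query lower bounds, and Section~\ref{Sec:Prox} applies it to the Proximal Sampler.

\subsection{Error of a Sampler with Few Queries}
\label{Sec:Main}

The proof of the following theorem is in Section~\ref{Sec:MainProof}.

\begin{theorem}\label{Thm:Main}
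There are universal constants $c, C > 0$ such that the following holds.
Let $0 < \delta \le \frac12$ and $Q \ge 1$ satisfy $Q^4 \le c\,\delta^2d/\log^{19}d$.
Then every $Q$-query sampler for $\V_\delta$ satisfies:
\begin{enumerate}
\item[(i)] For every order $q \ge CQ/\delta$, including $q = \infty$,
$$\sup_{V\in\V_\delta}\sR_q(\rho_V\,\|\,\nu_V) \ge \frac{c\,\delta^2 d}{Q^3\log^{18}d}.$$
\item[(ii)] In total variation distance,
$$\sup_{V\in\V_\delta}\TV(\rho_V,\nu_V) \ge \exp\left(-\frac{C\,Q^2\log(2Q)}{\delta}\right).$$
\end{enumerate}
\end{theorem}

The factor $\delta^2d$ in part (i) cannot be improved, as the next result shows.
Its sampler compares two Gaussian proposals, an idea used in~\cite{FYC23}.
See Section~\ref{Sec:TwoProof} for the proof.

\begin{proposition}\label{Prop:Two}
Draw $X, X'$ independently from $\N(0,I)$, and output the one with the smaller value of $V(x)-\frac12\|x\|^2$.
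This sampler makes two queries, and for every $V\in\V_\delta$,
$$\sR_\infty(\rho_V\,\|\,\nu_V) \le \log 2 + 2\delta^2d.$$
\end{proposition}

Gaussian targets cannot be the hard instances in part (i).

\begin{example}
Let $V(x) = \frac12x^\top Ax$ belong to $\V_\delta$.
There is a polynomial $P$ of degree $O(\log d)$ with $(1-\frac1d)s^{-1/2} \le P(s) \le s^{-1/2}$ on $[\frac12,\frac32]$.
For $X\sim\N(0,I)$, computing $P(A)X$ takes $O(\log d)$ gradient queries.
Its law is at most $(1-\frac1d)^{-d}\,\nu_V \le 4\nu_V$.
\end{example}

\subsection{Query Complexity in Strong Divergences}
\label{Sec:Complexity}

Solving for $Q$ gives the bounds stated in the introduction; the details are in Section~\ref{Sec:CorProof}.

\begin{corollary}\label{Cor:Complexity}
Consider a $Q$-query sampler for $\V_\delta$.
In each statement, the guarantee is assumed for all $V\in\V_\delta$.
\begin{enumerate}
\item[(i)] If $\sR_q(\rho_V\,\|\,\nu_V) \le r$, where $2 \le q \le \infty$ and $r \ge 1$, then
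$$Q \ge c\min\left\{\delta q,\; \frac{(\delta^2d/r)^{1/3}}{\log^6d},\; \frac{(\delta^2d)^{1/4}}{\log^5d}\right\}.$$
\item[(ii)] If $\sR_\infty(\rho_V\,\|\,\nu_V) \le 1$, and in particular if $\rho_V = \nu_V$, then $Q \ge c\,(\delta^2d)^{1/4}/\log^5d$.
\item[(iii)] If $\delta = \frac13$ and $\log(\rho_V/\nu_V)$ is $G$-Lipschitz with $G \ge 1$, then $Q \ge c\,d^{1/4}/(\sqrt G\log^5d)$.
\item[(iv)] If $\delta = \frac13$ and $\TV(\rho_V,\nu_V) \le \varepsilon \le \frac1{100}$, then
$$Q \ge c\min\left\{\sqrt{\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}},\; \frac{d^{1/4}}{\log^5d}\right\}.$$
\end{enumerate}
\end{corollary}

Part (i) shows that a linear dependence on the R\'enyi order is unavoidable until $q$ is about $d^{1/4}$.
Taking $q = \infty$ and $r = \log M$ gives the bound for warm starts.
Part (iii) shows that the uniform counterpart of a relative Fisher information guarantee has polynomial cost.

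\subsection{Cost of the Restricted Gaussian Oracle}
\label{Sec:Prox}

For a target proportional to $e^{-g}$ and a step size $\eta > 0$, the Proximal Sampler alternates between adding Gaussian noise and calling the \emph{restricted Gaussian oracle (RGO)}, which draws from
$$\nu^{X\mid Y}(x\mid y) \propto \exp\left(-g(x)-\frac{1}{2\eta}\|x-y\|^2\right).$$
A larger $\eta$ gives faster contraction~\cite{CCSW22,W25}, so one would like an exact and cheap RGO at $\eta \approx 1/L$, where $L$ is the smoothness of $g$.
The next result rules this out.
It is proved in Section~\ref{Sec:CorProof}.

\begin{corollary}\label{Cor:RGO}
Consider smooth $g$ with $\frac L3I \preceq \nabla^2g \preceq LI$, and suppose the mode of $\nu^{X\mid Y}(\cdot\mid y)$ is given.
Any implementation of the RGO with $\sR_\infty$ error at most $1$, exact implementations included, has a worst-case expected number of queries $Q$ with
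$$\max\{1,Q\} \ge c\,\frac{\min\{1,\eta L\}^{1/2}\,d^{1/4}}{\log^5d}.$$
If $\eta \le 1/(L\sqrt d)$, then two queries achieve $\sR_\infty$ error at most $1$.
\end{corollary}

Up to logarithms, the largest step size that permits $\sR_\infty$ error $1$ at polylogarithmic cost is therefore $1/(L\sqrt d)$.

\section{Discussion}

Subpolynomial sampling of well-conditioned log-concave distributions depends on being allowed to misjudge rare events.
Any algorithm with $d^{o(1)}$ queries overweights some tail event of some target by a factor $\exp(d^{1-o(1)})$.
No correction step of subpolynomial cost can turn it into a perfect sampler or a source of $O(1)$-warm starts.

The main remaining question is whether $d^{1/4}$ is the true complexity of perfect sampling, and whether $d/Q^3$ is the true rate for warm starts.
The accelerated proximal methods of~\cite{CCLZ26a,YGC26} also have exponent $1/4$.
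However, their guarantees are approximate and assume a warm start, so they do not give a matching upper bound.
Our method gives no polynomial lower bound at a fixed R\'enyi order or in relative Fisher information itself.
It also does not capture the joint dependence on $d$ and a large condition number.

\appendix

\section{Proofs for Section~\ref{Sec:Field} (Shifts of a Gaussian Field)}

\subsection{Proof of Lemma~\ref{Lem:Field} (Multiscale Field)}
\label{Sec:FieldProof}

\paragraph{Construction.}
Let $\ell_i = 2^{-i}R$, and let $N$ be the least index with $3\ell_N \le r_0$.
Put
$$J = \left\lceil\log_2\big(2(N+1)(K+1)^2\big)\right\rceil, \qquad m = J(N+1).$$
Since $R/r_0 = 1728K$ and $K \le d$, we have $\ell_N > r_0/6$, $N+1 \le C\log d$ and $m \le C\log^2d$.

Convolve $\one_{[0,1]}$ with a smooth probability density at scale $\frac1{4m}$.
This gives a smooth $\psi \ge 0$, supported in $U = [-\frac1{4m},1+\frac1{4m}]$, with $\sum_{k\in\Z}\psi(s-k) = 1$ and $|\psi^{(j)}| \le Cm^j$ for $j \le 3$.

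Draw $m$ independent \emph{grids}, $J$ at each level $i = 0,\dots,N$.
A grid $a$ of level $i$ consists of independent $\theta_a\sim\N(0,I)$ and $b_a\sim\mathrm{Unif}[0,1]$, and defines
$$s_a(u) = \langle\theta_a,u\rangle/\ell_i + b_a.$$
Let $\omega$ denote the collection of all grids.

A \emph{cell of level $i$} is a vector $n = (n_a)$ with one integer for each grid of level at most $i$.
For $i \ge 1$, its \emph{parent} $n^-$ is obtained by deleting the entries of level $i$.
Define
$$\psi_n(u) = \prod_a\psi(s_a(u)-n_a),$$
and say that $u$ \emph{touches} $n$ if $s_a(u)-n_a\in U$ for every entry $a$ of $n$.
We use four facts.
\begin{enumerate}
\item[(a)] The functions $\psi_n$ of each level sum to $1$, and each $\psi_n$ of level below $N$ is the sum over its children.
\item[(b)] A point that touches a cell also touches its parent.
\item[(c)] For fixed $\omega$ and $u$, all $\psi_n$ not touched by $u$ vanish on a common neighborhood of $u$.
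\item[(d)] At each level, a fixed point touches at most $(1+\frac1{2m})^m < 2$ cells in expectation.
Indeed, the counts multiply over independent grids, and each has mean $|U|$.
\end{enumerate}

Let $\cH$ be the space of functions $F(\omega,n)$ with $\|F\|^2 = \E_\omega\sum_nF(\omega,n)^2 < \infty$, where $n$ ranges over the cells of all levels.
For $n$ of level $i$, set
$$\Phi(u)(\omega,n) = \sigma_i\,\psi_n(u), \qquad \sigma_i = \frac{\epsilon\,\ell_i^2}{\Lambda\sqrt d}, \qquad \Lambda = C_*\log^9d,$$
where $C_*$ is a large universal constant.

The level-$i$ vector $(\psi_n(u))_n$ is the tensor product of the sequences $(\psi(s_a(u)-k))_{k\in\Z}$.
Each sequence has $\ell_2$ norm at most $1$, and its $j$-th derivative in $s_a$ has $\ell_2$ norm at most $Cm^j$ for $j \le 3$.
By the product rule, the derivative of the level-$i$ vector along unit vectors $v_1,\dots,v_j$ has norm at most
$$C\,(m/\ell_i)^j\,\prod_{k=1}^j\sum_a|\langle\theta_a,v_k\rangle|.$$
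The same holds for every $j$ with a constant depending on $j$.
Gaussians have finite moments, so $\Phi$ is smooth, and for $j \le 3$,
\begin{equation}\label{Eq:Deriv}
\big\|D^j\Phi(u)[v_1,\dots,v_j]\big\|^2 \le C\sum_{i=0}^N\sigma_i^2\,(m^2/\ell_i)^{2j}.
\end{equation}

\paragraph{Part (i):}
Consider $Z(u,v) = v^\top\nabla^2f(u)\,v$ for $\|u\| \le R$ and $\|v\| = 1$.
By~\eqref{Eq:Deriv}, its standard deviation is at most
$$s = \frac{Cm^4\sqrt{N+1}\;\epsilon}{\Lambda\sqrt d},$$
and
$$\|Z(u,v)-Z(u',v')\|_{L^2} \le Cs\left(\frac{m^2}{\ell_N}\|u-u'\| + \|v-v'\|\right).$$
Since $m^2R/\ell_N \le Cd^2$, the covering number at radius $xs$ is at most $(Cd^2/x)^{2d}$ for $0 < x \le 2$.
Apply~\eqref{Eq:Dudley} to $Z$ and $-Z$ with $\lambda = 4\sqrt d$.
With probability at least $1-2e^{-8d}$,
$$\sup|Z| \le Cs\sqrt{d\log d} \le \frac{C\epsilon\log^9d}{\Lambda} \le \epsilon,$$
provided $C_*$ is large enough.

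\paragraph{Part (ii):}
Call $\omega$ \emph{good} if, for every $i$, any two points $u_j,u_k$ that touch a common cell of level $i$ satisfy $\|u_j-u_k\| < 3\ell_i$.

Touching a common cell forces $|\langle\theta_a,u_j-u_k\rangle| \le \frac32\ell_i$ for all $J$ grids of level $i$.
If $\|u_j-u_k\| \ge 3\ell_i$, each of these independent events has probability at most $\P(|\N(0,1)| \le \frac12) < \frac12$.
By a union bound,
$$\P(\text{good}) \ge 1-(N+1)(K+1)^2\,2^{-J} \ge \tfrac12.$$

Fix a good $\omega$.
For each cell $n$ touched by one of the points, let $o(n) = o_j$, where $j$ is the least index such that $u_j$ touches $n$.
Put $\gamma_n = o(n)-o(n^-)$, with the convention $o(n^-) = 0$ at level $0$.
This is well defined by (b).
For all other cells put $\gamma_n = 0$.

Near $u_j$, only cells touched by $u_j$ contribute, by (c).
The sum over levels then telescopes by (a):
\begin{equation}\label{Eq:Telescope}
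\sum_n\gamma_n\psi_n(u) = \sum_{n\text{ of level }N\text{ touched by }u_j}o(n)\,\psi_n(u) = o_j.
\end{equation}
For the last equality, note that two points touching a common cell of level $N$ are at distance less than $r_0$.
By~\eqref{Eq:Lip} their offsets differ by less than $h$, so they are equal.

For $n$ of level $i$, define
$$F(\omega,n) = \frac{\one\{\omega\text{ good}\}}{\P(\text{good})}\cdot\frac{\gamma_n}{\sigma_i}.$$
Then $\langle F,\partial^\alpha\Phi(u_j)\rangle = \E[\sum_n\gamma_n\,\partial^\alpha\psi_n(u_j)\mid\text{good}]$.
By~\eqref{Eq:Telescope}, this is $o_j$ for $\alpha = 0$ and $0$ otherwise.

It remains to bound the norm.
At level $i \ge 1$, the points defining $o(n)$ and $o(n^-)$ both touch $n^-$, so $|\gamma_n| \le 3\ell_{i-1}h/r_0 = 6\ell_ih/r_0$.
At level $0$, comparing with $u_0$ gives $|\gamma_n| \le \ell_0h/r_0$.
Using (d),
$$\|F\|^2 \le 4\cdot2(K+1)\sum_{i=0}^N\frac{36\,\ell_i^2h^2}{r_0^2\,\sigma_i^2}
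\le \frac{CKh^2\Lambda^2d}{\epsilon^2r_0^2}\sum_{i=0}^N\frac1{\ell_i^2}
\le \frac{CKh^2\Lambda^2d}{\epsilon^2r_0^4}.$$
Substituting $r_0$ and $\Lambda$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{Lem:Shift} (Change of Measure)}
\label{Sec:ShiftProof}

By Gram--Schmidt, write $v_i = \sum_{k\le i}c_{ik}e_k$.
If $v_i$ lies in the span of the earlier vectors, take $e_i = 0$ and $c_{ii} = 0$.
Let $\zeta_i = W(e_i)$ if $e_i \ne 0$, and let $\zeta_i$ be a fresh standard Gaussian otherwise.

Each $e_i$ is determined by the past and is orthogonal to all earlier measurements.
So, whatever the offsets, $\zeta_i$ is standard Gaussian given the past.
With zero offsets, the answers follow the recursion
\begin{equation}\label{Eq:Recursion}
y_i = \sum_{k\le i}c_{ik}\,\zeta_k.
\end{equation}

Define $D_i = (a_i-\sum_{k<i}c_{ik}D_k)/c_{ii}$ if $c_{ii} \ne 0$, and $D_i = 0$ otherwise.
Call a transcript \emph{consistent} if $a_i = \sum_{k\le i}c_{ik}D_k$ for every $i$.
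Both $D_i$ and the $i$-th equation depend only on the seed and $y_1,\dots,y_{i-1}$.

If $w(T) > 0$, induction gives $D_i = \langle F,e_i\rangle$.
Then $T$ is consistent, and $B := \sum_iD_i^2 \le \beta$ by Bessel's inequality.

With offsets $a$, we have $y_i = \sum_{k\le i}c_{ik}(\zeta_k+D_k)$ as long as the consistency equations hold.
On consistent transcripts, the law with offsets $a$ therefore agrees with the law of~\eqref{Eq:Recursion} driven by variables with conditional distributions $\N(D_i,1)$.
Put $M = \sum_iD_i\zeta_i$.
Multiplying the conditional density ratios gives
$$\E_a[w] = \E_0\big[w\,e^{M-B/2}\big].$$
Successive conditioning gives $\E_0[e^{-M-B/2}] = 1$.
By the Cauchy--Schwarz inequality,
$$(\E_0[w])^2 \le \E_0\big[we^{M-B/2}\big]\;\E_0\big[we^{-M+B/2}\big] \le \E_a[w]\;e^\beta\,\E_0\big[e^{-M-B/2}\big] = e^\beta\,\E_a[w].$$
This is the claim. \qed

\section{Proofs for Section~\ref{Sec:Lower} (Lower Bounds for Sampling)}

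\subsection{Proof of Theorem~\ref{Thm:Main} (Error with Few Queries)}
\label{Sec:MainProof}

Since $\V_{\delta/50}\subset\V_\delta$, we may assume $\delta \le \frac1{100}$ after changing the constants.
Let $K = \lceil4Q\rceil \le 5Q$.
If $c$ is small, the hypothesis forces $K \le d$ and makes $d$ as large as we need.

\paragraph{(1) Reduction to a shell.}
Let $S = \{x : \sqrt d/6 \le \|x\| \le 6\sqrt d\}$.
Every $V\in\V_\delta$ satisfies $\frac14\|x\|^2 \le V(x) \le \frac34\|x\|^2$, so
$$\nu_V(x) \le \left(\tfrac{3}{4\pi}\right)^{d/2}e^{-\|x\|^2/4}.$$
The ball of radius $\sqrt d/6$ has volume at most $(2\pi e/36)^{d/2}$, and hence mass at most $(e/24)^{d/2} \le e^{-d}$.
For $\|x\| > 6\sqrt d$ we have $e^{-\|x\|^2/4} \le e^{-9d/2}e^{-\|x\|^2/8}$, so this region has mass at most $6^{d/2}e^{-9d/2} \le e^{-d}$.
Thus $\nu_V(S^c) \le 2e^{-d}$.

If $\rho_V(S) < \frac12$ for some $V$, then $\TV(\rho_V,\nu_V) \ge \frac13$, and~\eqref{Eq:Holder} gives $\sR_2(\rho_V\,\|\,\nu_V) \ge d-3$.
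Both claims follow in that case.
So we assume $\rho_V(S) \ge \frac12$ for all $V\in\V_\delta$.

\paragraph{(2) Potentials built from a field.}
Let $\chi(u) = \chi_0(\|u\|/\sqrt d)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$ that equals $1$ on $[0,6]$ and $0$ on $[12,\infty)$.
For smooth $G\colon\R^d\to\R$, define
$$V[G](u) = \tfrac12\|u\|^2 + \chi(u)\big(G(u)-G(0)-\langle\nabla G(0),u\rangle\big).$$
With $R = 12\sqrt d$, we have $\|\nabla\chi\| \le C/R$ and $\|\nabla^2\chi\|_\op \le C/R^2$.
By Taylor's theorem and the product rule, there is $C_0 \ge 1$ such that
\begin{equation}\label{Eq:InClass}
\sup_{\|u\|\le R}\|\nabla^2G(u)\|_\op \le \delta/C_0 \quad\Longrightarrow\quad V[G]\in\V_\delta.
\end{equation}
Let $f$ be the field of Lemma~\ref{Lem:Field} with $\epsilon = \delta/(2C_0)$.

We simulate the sampler on $V[G]$ using queries to $G$.
First query $G$ at $u_0 = 0$.
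A query of the sampler at $u$ with $\|u\| \le R$ is answered by querying $G$ at $u$.
A query with $\|u\| > R$ needs no information about $G$, and we spend a dummy query at $0$.

If the sampler stops within $K$ queries, let $X$ be its output and pad with dummy queries at $0$.
Otherwise, stop it after $K$ queries and let $X = 0\notin S$.
The transcript $T$ of this simulation determines the points $u_0,\dots,u_K$ and $X$.

For $o = (o_0,\dots,o_K)$, let $\P_o$ be the law of $T$ when $G = f$, except that $o_j$ is added to the value returned at $u_j$.
The returned derivatives are unchanged.
This is the setting of Lemma~\ref{Lem:Shift}, with measurement vectors $\partial^\alpha\Phi(u_j)$.

When $V[f]\in\V_\delta$, the sampler exceeds $K$ queries with probability at most $\frac14$, by Markov's inequality.
Hence
\begin{equation}\label{Eq:Shell}
\P_0(X\in S) \ge (1-2e^{-8d})\left(\tfrac12-\tfrac14\right) \ge \tfrac15.
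\end{equation}

\paragraph{(3) The staircase.}
Set
$$h_- = 150\log(2K), \qquad h_+ = \frac{\epsilon^2d}{8C_1K^4\log^{18}d}.$$
The hypothesis of the theorem gives $h_- \le h_+$.
Fix $h\in[h_-,h_+]$ and put
$$t = K\sqrt{C_2h/\delta},$$
where $C_2$ is a large universal constant.
Then $t \ge 240K$ and $hK \le t^2$.
Also $t^2 \le d$, since $d$ is large.

Let $z\sim\N(0,I)$ be independent of $f$ and the seed, and define
$$\tau(u) = \frac{\langle z,u\rangle}{\sqrt d}, \qquad A_z = \{x\in S : \langle z,x\rangle \ge t\|x\|\}.$$
Every fixed $x\in S$ belongs to $A_z$ with the same probability
$$p = \P(\N(0,1) \ge t) \ge e^{-t^2}.$$
On $A_z$ we have $\tau \ge t/6$.

Divide $[t/12,t/6]$ into $4K$ closed intervals of length $\Delta = t/(48K)$.
Fix a smooth nondecreasing function $b$ with $b = 0$ on $(-\infty,0]$ and $b = 1$ on $[1,\infty)$.
For a set $\Sigma$ of $K$ of these intervals, the \emph{staircase} is
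$$\varphi_{z,\Sigma}(u) = h\sum_{[s,s+\Delta]\in\Sigma}b\left(\frac{\tau(u)-s}{\Delta}\right).$$
It vanishes where $\tau \le t/12$ and equals $hK$ on $A_z$.
It is locally constant wherever $\tau$ avoids the intervals of $\Sigma$.

If $\|z\| \le 5\sqrt d$, then
\begin{equation}\label{Eq:StairHess}
\|\nabla^2\varphi_{z,\Sigma}\|_\op \le \frac{25\,h\,\|b''\|_\infty}{\Delta^2} \le \frac{C\delta}{C_2} \le \epsilon,
\end{equation}
where the last step fixes our choice of $C_2$.

\paragraph{(4) One staircase fits many transcripts.}
A \emph{pattern} is a pair $(\Sigma,o)$ with $o_0 = 0$ and $o_1,\dots,o_K\in\{0,h,\dots,Kh\}$.
There are at most $\Gamma = (16(K+1))^K$ patterns.
Since $h \ge h_-$, we have $200\,\Gamma^2 \le e^{hK/8}$.

Say that $(T,z)$ \emph{fits} $(\Sigma,o)$ if all of the following hold:
\begin{itemize}
\item $X\in A_z$;
\item for every $j$, $\tau(u_j)$ avoids the intervals of $\Sigma$ and $\varphi_{z,\Sigma}(u_j) = o_j$;
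\item the points $u_j$ and the offsets $o_j$ satisfy~\eqref{Eq:Lip}.
\end{itemize}
For a fixed transcript $T$, define
$$w_{\Sigma,o}(T) = \frac1p\,\P_z\big((T,z)\text{ fits }(\Sigma,o)\big)\in[0,1].$$

We claim that $\sum_{\Sigma,o}w_{\Sigma,o}(T) \ge \frac12$ whenever $X\in S$.
Write $z = \xi X/\|X\|+z_\perp$ with $z_\perp\perp X$.
The event $X\in A_z$ is the event $\xi \ge t$.
Given this event, with probability at least $1-e^{-t^2}-(K+1)^2e^{-t^2/2} \ge \frac12$, we have
$$\xi \le 2t \qquad\text{and}\qquad |\langle z_\perp,u_j-u_k\rangle| \le t\|u_j-u_k\| \quad\text{for all }j,k.$$
For such $z$ we get $|\tau(u_j)-\tau(u_k)| \le 3t\|u_j-u_k\|/\sqrt d$.

Since $\tau(u_0) = 0$, the numbers $\tau(u_j)$ meet at most $2K$ of the $4K$ intervals.
Choose $\Sigma$ among the remaining ones, and let $o_j = \varphi_{z,\Sigma}(u_j)$.
Every step between $\tau(u_j)$ and $\tau(u_k)$ occupies a whole interval of length $\Delta$, so
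$$|o_j-o_k| \le \frac h\Delta\,|\tau(u_j)-\tau(u_k)| \le \frac{144Kh}{\sqrt d}\,\|u_j-u_k\|.$$
This is~\eqref{Eq:Lip}, and the claim follows.

By the claim and~\eqref{Eq:Shell}, some pattern has $\E_0[w_{\Sigma,o}] \ge 1/(10\Gamma)$.
Fix this deterministic pattern, and write $w = w_{\Sigma,o}$ and $\varphi = \varphi_{z,\Sigma}$.

By Lemma~\ref{Lem:Field}(ii) and $h \le h_+$, the hypothesis of Lemma~\ref{Lem:Shift} holds with $\beta = hK/8$.
Therefore
\begin{equation}\label{Eq:Shifted}
\E_o[w] \ge \frac{e^{-hK/8}}{100\,\Gamma^2} \ge 2e^{-hK/4}.
\end{equation}

\paragraph{(5) The sampler still reaches the tail.}
Using the same field and seed, run the simulation twice: once on $f$ with offsets $o$, and once on $G = f+\varphi$ without offsets.
The transcript $T$ of the first run is independent of $z$.

If $(T,z)$ fits $(\Sigma,o)$, then $\varphi$ equals $o_j$ near each $u_j$.
By induction on $j$, the two runs then have the same transcript.
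So by~\eqref{Eq:Shifted}, the second run has $X\in A_z$ with probability at least
\begin{equation}\label{Eq:Planted}
p\,\E_o[w] \ge 2p\,e^{-hK/4}.
\end{equation}

Write $V = V[f+\varphi] = V[f]+\chi\varphi$ and $\mu = \nu_{V[f]}$.
Let $\mathcal A$ be the event, depending only on $(f,z)$, that
$$\sup_{\|u\|\le R}\|\nabla^2f(u)\|_\op \le \epsilon, \qquad \|z\| \le 5\sqrt d, \qquad \E_\mu[\tau] \le t/24.$$
On $\mathcal A$, both $V[f]$ and $V$ belong to $\V_\delta$, by~\eqref{Eq:InClass} and~\eqref{Eq:StairHess}.

The first two conditions fail with total probability at most $3e^{-8d}$.
For the third, fix $f$ satisfying the first.
Integration by parts gives $\E_\mu[\nabla V[f]] = 0$ and $\E_\mu\langle x,\nabla V[f](x)\rangle = d$.
Thus $\E_\mu\|x\|^2 \le 2d$, and
$$\|\E_\mu[x]\| = \big\|\E_\mu\big[x-\nabla V[f](x)\big]\big\| \le \delta\sqrt{2d}.$$
As a function of $z$, the mean $\E_\mu[\tau]$ is therefore a centered Gaussian with variance at most $2\delta^2$.
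It exceeds $t/24$ with probability at most $\exp(-t^2/(2304\,\delta^2)) \le e^{-4t^2}$.

Altogether, $\P(\mathcal A^c) \le 4e^{-4t^2} \le p\,e^{-hK/4}$.
Subtracting this from~\eqref{Eq:Planted} gives
\begin{equation}\label{Eq:RhoSide}
\bar\rho := \E\big[\one_{\mathcal A}\,\rho_V(A_z)\big] \ge p\,e^{-hK/4} \ge e^{-2t^2}.
\end{equation}

\paragraph{(6) The target gives the tail much less mass.}
On $\mathcal A$, the function $\tau$ is $5$-Lipschitz, so $\mathrm{Var}_\mu(\tau) \le 50$ by~\eqref{Eq:Conc}.
Since $t \ge 240$, Chebyshev's inequality gives $\mu(\tau \le t/12) \ge \frac12$.

The function $\chi\varphi$ vanishes on $\{\tau \le t/12\}$ and equals $hK$ on $A_z$.
Hence
$$\nu_V(A_z) = \frac{e^{-hK}\mu(A_z)}{\E_\mu[e^{-\chi\varphi}]} \le 2e^{-hK}\mu(A_z).$$
The measure $\mu$ does not depend on $z$, so $\E[\mu(A_z)] \le p$.
We conclude that
\begin{equation}\label{Eq:NuSide}
\bar\nu := \E\big[\one_{\mathcal A}\,\nu_V(A_z)\big] \le 2p\,e^{-hK}.
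\end{equation}

\paragraph{Part (i):}
By monotonicity in the order, it suffices to treat $q = 1+8C_2K/\delta$.
Let $r$ be the supremum of $\sR_q(\rho_V\,\|\,\nu_V)$ over $\V_\delta$, which we may assume finite.

Apply~\eqref{Eq:Holder} on $\mathcal A$ and average.
By Jensen's inequality, $\bar\rho \le (e^r\bar\nu)^{1-1/q}$.
With~\eqref{Eq:RhoSide} and~\eqref{Eq:NuSide}, this gives
$$r \ge \log\frac{\bar\rho}{\bar\nu}+\frac{\log\bar\rho}{q-1} \ge \frac{3hK}{4}-\log2-\frac{2t^2}{q-1} = \frac{hK}{2}-\log2 \ge \frac{hK}{4}.$$
Taking $h = h_+$ yields $r \ge c\,\delta^2d/(Q^3\log^{18}d)$.

\paragraph{Part (ii):}
The supremum of $\TV(\rho_V,\nu_V)$ over $\V_\delta$ is at least $\bar\rho-\bar\nu \ge \frac12\bar\rho \ge \frac12e^{-2t^2}$.
Taking $h = h_-$ gives $t^2 \le CQ^2\log(2Q)/\delta$, as required. \qed

\subsection{Proof of Proposition~\ref{Prop:Two} (Two-Query Sampler)}
\label{Sec:TwoProof}

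Let $\phi(x) = V(x)-\frac12\|x\|^2$, and let $\gamma$ be the standard Gaussian density.
However ties are broken, Markov's inequality gives
$$\rho_V(x) \le 2\gamma(x)\,\P\big(\phi(X') \ge \phi(x)\big) \le 2\gamma(x)\,e^{-\phi(x)}\,\E e^{\phi(X')} = 2\nu_V(x)\,\E e^{\phi(X')-\phi(X)}.$$

We bound the last factor by the rotation argument of Maurey and Pisier~\cite{P86}.
Let $X_s = X\cos s+X'\sin s$.
Then $(X_s,\dot X_s)$ has the same law as $(X,X')$, and
$$\phi(X')-\phi(X) = \int_0^{\pi/2}\langle\nabla\phi(X_s),\dot X_s\rangle\,ds.$$
By Jensen's inequality and $\|\nabla\phi(x)\| \le \delta\|x\|$,
$$\E e^{\phi(X')-\phi(X)} \le \E e^{\frac\pi2\langle\nabla\phi(X),X'\rangle} \le \E e^{\pi^2\delta^2\|X\|^2/8} = \left(1-\frac{\pi^2\delta^2}{4}\right)^{-d/2} \le e^{2\delta^2d}.$$
The last step uses $\delta \le \frac12$. \qed

\subsection{Proofs of Corollaries~\ref{Cor:Complexity} and~\ref{Cor:RGO} (Query Complexity)}
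\label{Sec:CorProof}

\begin{proof}[Proof of Corollary~\ref{Cor:Complexity}]
\textbf{Part (i):}
Suppose $Q$ is below a small multiple of both the first and the third term.
Then Theorem~\ref{Thm:Main}(i) applies and gives $Q^3 \ge c\,\delta^2d/(r\log^{18}d)$, which is the second term.

\medskip\noindent\textbf{Part (ii):}
Take $q = \infty$ and $r = 1$ in part (i).
If $\delta^2d \ge \log^{12}d$, the third term is the minimum.
Otherwise the claim follows from $Q \ge 1$.

\medskip\noindent\textbf{Part (iii):}
Let $\phi = \log(\rho_V/\nu_V)$, so that $\E_{\nu_V}\phi \le 0$.
By~\eqref{Eq:Conc}, for $q \ge 2$,
$$\sR_q(\rho_V\,\|\,\nu_V) \le \frac{q^2G^2}{q-1} \le 2qG^2.$$
If the hypothesis of Theorem~\ref{Thm:Main} fails, we are done.
Otherwise take $q$ to be a large constant multiple of $Q$.
This gives $G^2 \ge c\,d/(Q^4\log^{18}d)$, and the claim follows.

\medskip\noindent\textbf{Part (iv):}
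Either the hypothesis of Theorem~\ref{Thm:Main} fails, or its part (ii) gives $Q^2\log(2Q) \ge c\log(1/\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:RGO}]
Let $\lambda = \frac1\eta+\frac{2L}{3}$ and
$$\delta = \frac{L}{3\lambda} = \frac{\eta L}{3+2\eta L}, \qquad\text{so that}\qquad \tfrac15\min\{1,\eta L\} \le \delta < \tfrac12.$$
Given $V\in\V_\delta$, the function $g(x) = V(\sqrt\lambda\,x)-\frac{1}{2\eta}\|x\|^2$ satisfies $\frac L3I \preceq \nabla^2g \preceq LI$.
A query to $g$ costs one query to $V$.
The RGO distribution at $y = 0$ has mode $0$, and it becomes $\nu_V$ after scaling by $\sqrt\lambda$.
The lower bound now follows from Corollary~\ref{Cor:Complexity}(ii).

Conversely, center any RGO distribution at its mode and scale it by $\sqrt\lambda$.
The result is $\nu_V$ for some $V\in\V_\delta$.
If $\eta \le 1/(L\sqrt d)$, then $\delta^2d \le \frac19$, and Proposition~\ref{Prop:Two} gives error at most $\log2+\frac29 < 1$.
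\end{proof}

\begin{thebibliography}{99}

\bibitem{AT07} R.~J. Adler and J.~E. Taylor. \emph{Random Fields and Geometry}. Springer, 2007.

\bibitem{AC23} J.~M. Altschuler and S.~Chewi. Faster high-accuracy log-concave sampling via algorithmic warm starts. arXiv:2302.10249, 2023.

\bibitem{BGL14} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{CCLZ26a} F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler. arXiv:2609.06905, 2026.

\bibitem{CCLZ26b} F.~Chen, S.~Chewi, J.~Lu, and M.~S. Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710, 2026.

\bibitem{CCRZ26} F.~Chen, S.~Chewi, A.~Rakhlin, and M.~S. Zhang. Exact simulation of diffusions and improved algorithms for log-concave sampling. arXiv:2608.05022, 2026.

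\bibitem{CCSW22} Y.~Chen, S.~Chewi, A.~Salim, and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. In \emph{COLT}, 2022.

\bibitem{Chewi23} S.~Chewi, J.~de~Dios~Pont, J.~Li, C.~Lu, and S.~Narayanan. Query lower bounds for log-concave sampling. In \emph{FOCS}, 2023.

\bibitem{DIIM04} M.~Datar, N.~Immorlica, P.~Indyk, and V.~S. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

\bibitem{FYC23} J.~Fan, B.~Yuan, and Y.~Chen. Improved dimension dependence of a proximal algorithm for sampling. In \emph{COLT}, 2023.

\bibitem{Guo26} W.~Guo, B.~Yuan, Y.~He, J.~Liang, M.~Tao, and Y.~Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442, 2026.

\bibitem{KZ24} Y.~Kook and M.~S. Zhang. R\'enyi-infinity constrained sampling with $d^3$ membership queries. arXiv:2407.12967, 2024.

\bibitem{LN05} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Inventiones Mathematicae}, 160:59--95, 2005.

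\bibitem{LST21} Y.~T. Lee, R.~Shen, and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. In \emph{COLT}, 2021.

\bibitem{LST21b} Y.~T. Lee, R.~Shen, and K.~Tian. Lower bounds on Metropolized sampling methods for well-conditioned distributions. arXiv:2106.05480, 2021.

\bibitem{MV21} O.~Mangoubi and N.~K. Vishnoi. Sampling from log-concave distributions with infinity-distance guarantees. arXiv:2111.04089, 2021.

\bibitem{OpenAI26} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{P86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Mathematics 1206. Springer, 1986.

\bibitem{RR07} A.~Rahimi and B.~Recht. Random features for large-scale kernel machines. In \emph{NeurIPS}, 2007.

\bibitem{W25} A.~Wibisono. Mixing time of the proximal sampler in relative Fisher information via strong data processing inequality. In \emph{COLT}, 2025. arXiv:2502.05623.

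\bibitem{YGC26} B.~Yuan, W.~Guo, and Y.~Chen. Reflected proximal dynamics for accelerated high-accuracy log-concave sampling and beyond. arXiv:2610.16248, 2026.

\bibitem{ZS26a} H.~Zhou and T.~Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813, 2026.

\bibitem{ZS26b} H.~Zhou and T.~Suzuki. On complexity of Gaussian sampling. arXiv:2610.20492, 2026.

\end{thebibliography}

\end{document}
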